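\documentclass[12pt]{amsart}
\usepackage{amsfonts,latexsym,amssymb,amsmath}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\lra}{\longrightarrow}

\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}\newtheorem{Cor}{Corollary}

\begin{document}

\title[Arbitrarily pinched Anosov diffeomorphisms]
{{\bf Existence of arbitrarily pinched Anosov diffeomorphisms on non-toral nilmanifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
An Anosov automorphism of a nilmanifold lives on a torus as soon as its stable
exponents and its unstable exponents each vary by a factor less than two.
We show that for Anosov diffeomorphisms, and for expanding maps, no pinching
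independent of the dimension has such a consequence. In dimension $d$, the
pinching that forces flatness differs from one by an amount of order $1/d$.
As an application, complex hyperbolic spaces are quasi-isometric to negatively
curved manifolds whose curvature pinching tends to one with the dimension.
\end{abstract}
\maketitle

We realize the Heisenberg group $\H^n$ on $\R^n\times\R^n\times\R$, with product
\[
(p,q,z)\,(\tilde p,\tilde q,\tilde z)=(p+\tilde p,\;q+\tilde q,\;z+\tilde z+p\cdot\tilde q).
\]
Its Lie algebra $\fh$ is spanned by the left invariant fields
\[
P_i=\der_{p_i},\qquad Q_i=\der_{q_i}+p_i\der_z,\qquad Z=\der_z,
\]
which we declare orthonormal. The dual forms are $dp_i$, $dq_i$ and
$\alpha=dz-p\cdot dq$, and vectors in the kernel of $\alpha$ are called
{\em horizontal}. We use the automorphisms
\[
\delta_\lambda(p,q,z)=(\lambda p,\lambda q,\lambda^2z),\qquad
\beta_\lambda(p,q,z)=(\lambda p,q,\lambda z),
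\]
and we denote their differentials by the same symbols.

The letter $M$ stands for either of the closed nilmanifolds
\[
M_1=\H^n(\Z)\backslash\H^n,\qquad M_2=\Gamma\backslash(\H^n\times\H^n).
\]
Here $\Gamma$ consists of the pairs $(\gamma,\bar\gamma)$, where $\gamma$ has
coordinates in $\Z[\sqrt2]$ and the bar is Galois conjugation, as in the example
of Borel and Smale, \cite{Sma}. The fundamental groups are not virtually
abelian, so neither manifold carries a flat metric.
A number $\lambda>1$ is {\em admissible} for $M_1$ if it is an integer, and for
$M_2$ if it is a power of $3+2\sqrt2$. For such $\lambda$ we have smooth maps
$A_\lambda,B_\lambda:M\lra M$. They are induced by $\delta_\lambda$ and
$\beta_\lambda$ on $M_1$, and by $\delta_\lambda\times\delta_{1/\lambda}$ and
$\beta_\lambda\times\beta_{1/\lambda}$ on $M_2$.
Left invariant frames identify the tangent spaces of $M_1$ with $\fh$ and those
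of $M_2$ with $\fh\oplus\fh$.

\begin{Def}{\rm
Let $f$ be an Anosov diffeomorphism of a closed manifold, with unstable bundle
$E^u$, or an expanding map, in which case $E^u$ is the whole tangent bundle. Set
\[
a_u=\lim_{k\to\infty}\Big(\min_{v}|df^kv|\Big)^{1/k},\qquad
b_u=\lim_{k\to\infty}\Big(\max_{v}|df^kv|\Big)^{1/k},
\]
where $v$ ranges over the unit vectors of $E^u$, and let
$\kappa_u(f)=\log b_u/\log a_u$. The {\em pinching} $\kappa(f)$ is $\kappa_u(f)$
for an expanding map. For an Anosov diffeomorphism it is the larger of
$\kappa_u(f)$ and $\kappa_s(f)=\kappa_u(f^{-1})$.
}\end{Def}

The pinching is at least one and does not depend on the metric. When it is close
to one, the Mather spectrum of an Anosov diffeomorphism lies in two annuli that
are thin on a logarithmic scale.

\begin{Rem}\label{alg}{\rm
Let $L$ be an affine Anosov or expanding map of an infranilmanifold, modelled on
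a nonabelian Lie algebra $\fn$. Then $\kappa(L)\geq2$; compare \cite{Bri}.
Indeed, call {\em exponents} the logarithms of the moduli of the eigenvalues of
the linear part, and let $\chi_0$ be the least absolute value of an exponent.
Inverting $L$ if necessary, we can assume that $\chi_0$ is itself an exponent.
The determinant on $[\fn,\fn]$ is a nonzero integer, hence $[\fn,\fn]$ carries a
positive exponent. This is a sum $\chi+\chi'$ of two exponents. If both are
positive, then $\chi+\chi'\geq2\chi_0$. If $\chi'<0$, then
$\chi=(\chi+\chi')+|\chi'|\geq2\chi_0$.
}\end{Rem}

To go below two, we will alternate $A_\lambda$ with maps that make prescribed
directions horizontal. The following lemma is a known case of the $h$-principle
of M. Gromov and Y. Eliashberg, \cite{GE}.

\begin{Lem}\label{imm}
Let $X_1,\ldots,X_k$ be smooth vector fields on a closed manifold $X$, linearly
independent at every point, and let $m>k$. Then there is a smooth map
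$u:X\lra\R^m$ such that $X_1u,\ldots,X_ku$ are linearly independent at every point.
\end{Lem}
{\sc Proof.}
Gromov's convex integration theorem states that an open, ample, first order
relation has a solution whenever it has a formal one, see Section~2.4 of
\cite{Gro86} or Chapter~18 of \cite{EM}. Our relation asks that $du$ be
injective on the span $E$ of the $X_i$. It is open, and it has a formal solution
since $E$ is a trivial bundle. To check ampleness, fix a linear map
$\Lambda:T_xX\lra\R^m$ and a covector $\ell$. Consider the set of $v\in\R^m$ for
which $\Lambda+v\otimes\ell$ is injective on $E_x$. This set is empty, or all of
$\R^m$, or the complement of an affine subspace of dimension $k-1\leq m-2$.
When nonempty, it is therefore connected and its convex hull is $\R^m$. $\Box$

\vskip.2cm
From now on we fix integers $m\geq1$ and $n\geq2m+2$. We split
\[
q=(s,t)\in\R^m\times\R^{n-m},\qquad p=(p',p'')\in\R^m\times\R^{n-m}.
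\]
The group $\H^n$ acts on $M$ on the right, through the first factor in the case
of $M_2$. Vectors of $\fh$ are viewed as tangent to the orbits, and differential
forms are restricted to the orbits. Let $\T^m=\R^m/\Z^m$ and define
$\sigma:M\lra\T^m$ to be the coordinate $s$ on $M_1$, and the sum of the
coordinates $s$ of the two factors on $M_2$. In both cases $d\sigma=ds$ along
the orbits.

Given a smooth $g:M\lra\H^n$, the map $\Phi(x)=x\,g(x)$ preserves each orbit. We
write $D\Phi(x):\fh\lra\fh$ for its differential along the orbit. If
$g=(b,a,0)$, then $\Phi$ reads $(p+b,\,q+a,\,z+p\cdot a)$ in coordinates, so that
\begin{equation}\label{pull}
\begin{gathered}
\Phi^*dp=dp+db,\qquad \Phi^*dq=dq+da,\\
\Phi^*\alpha=\alpha+a\cdot dp-b\cdot(dq+da).
\end{gathered}
\end{equation}
For $e\in\fh$, let $\bar e$ be its orthogonal projection onto the span of
$P_1,\ldots,P_n,Z$.

\begin{Lem}\label{hor}
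Let $Y$ be a closed manifold and let $1\leq k<m$. Suppose that
$e_1,\ldots,e_k:Y\lra\fh$ are smooth and that $\bar e_1,\ldots,\bar e_k$ are
everywhere linearly independent. Then there is a smooth $g:Y\times M\lra\H^n$
such that the maps $\Phi_y(x)=x\,g(y,x)$ satisfy, for all $y$ and $x$,
\begin{enumerate}
\item[(i)] $D\Phi_y(x)$ is invertible;
\item[(ii)] the vectors $D\Phi_y(x)e_i(y)$ are horizontal;
\item[(iii)] their images under $dp$ are linearly independent.
\end{enumerate}
\end{Lem}
{\sc Proof.}
We apply Lemma~\ref{imm} to the vector fields $(0,\bar e_i(y))$ on $Y\times M$
and obtain $u_0:Y\times M\lra\R^m$. For $\ep>0$ and an admissible number $N$, set
\[
u(y,x)=\ep\,u_0(y,B_Nx).
\]
Throughout the proof we differentiate along the orbits, with $y$ fixed.
Since $\beta_NQ_j=Q_j$, we can fix $\ep$ so that the matrix with columns
$Q_1u,\ldots,Q_nu$ has operator norm at most $1/4$ for every $N$. On the other hand,
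\begin{equation}\label{du}
du(e_i)=\ep N\,du_0(\bar e_i)+\ep\,du_0(e_i-\bar e_i),
\end{equation}
where the right hand side is evaluated at $(y,B_Nx)$.

The torus $\T^m$ embeds in $\R^{m+1}$ and $n-m\geq m+2$. Hence there is an
immersion $\nu$ of $\T^m$ into the unit sphere of $\R^{n-m}$.
We set $\hat\nu=\nu(\sigma+u)$ and look for $g=(b,a,0)$ of the form
\[
b=(0,\hat\nu),\qquad a=(u,\xi),
\]
where $\xi:Y\times M\lra\R^{n-m}$ satisfies $\xi\cdot\hat\nu=0$. This constraint
gives $\hat\nu\cdot d\xi=-\xi\cdot d\hat\nu$, so \eqref{pull} becomes
\begin{equation}\label{lin}
\Phi_y^*\alpha=\alpha+u\cdot dp'-\hat\nu\cdot dt+\xi\cdot(dp''+d\hat\nu).
\end{equation}
No derivative of $\xi$ is left. Let $\Pi$ be the orthogonal projection onto
$\hat\nu^\perp$ and define
\[
\gamma_i=(\alpha+u\cdot dp'-\hat\nu\cdot dt)(e_i),\qquad
L_i=\frac1N\,\Pi\big((dp''+d\hat\nu)(e_i)\big).
\]
By \eqref{lin}, condition (ii) amounts to the linear system
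\begin{equation}\label{sys}
\xi\cdot L_i=-\gamma_i/N,\qquad i=1,\ldots,k.
\end{equation}

In view of \eqref{du}, both $\gamma_i$ and $L_i$ are obtained by evaluating at
\[
\big(y,\;\sigma(x),\;B_Nx,\;1/N\big)
\]
smooth functions on $Y\times\T^m\times M\times[0,1]$ that do not depend on $N$.
When the last variable is zero, the function giving $L_i$ equals
\[
\ep\,d\nu_{\sigma+\ep u_0}\big(du_0(\bar e_i)\big).
\]
These $k$ vectors are linearly independent, by the choice of $u_0$ and $\nu$.
By compactness, they remain so when the last variable lies in some interval
$[0,r]$ with $r>0$. For $N\geq1/r$, the system \eqref{sys} then has exactly one
solution in the span of the $L_i$. It is orthogonal to $\hat\nu$ and has the form
\[
\xi(y,x)=\frac1N\,W\big(y,\sigma(x),B_Nx,1/N\big),
\]
with $W$ smooth on $Y\times\T^m\times M\times[0,r]$ and independent of $N$.
This proves (ii). Since $\Phi_y^*dp''=dp''+d\hat\nu$, the independence of the
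$L_i$ also proves (iii).

It remains to obtain (i). The derivatives $Q_j\sigma$ are constant and
$\beta_NQ_j=Q_j$, hence $Q_j\xi=O(1/N)$ uniformly. We fix $N$ so large that the
$n\times n$ matrix $J$ with columns $Q_ja$ has norm at most $1/2$.
Now $\Phi_y=\Theta\circ\Psi$, where
\[
\Psi(x)=x\,(0,a(y,x),0),\qquad \Theta(x)=x\,\big((0,\nu(\sigma(x))),0,0\big).
\]
The map $\Theta$ preserves $\sigma$, so it is a diffeomorphism, inverted by
replacing $\nu$ with $-\nu$. Suppose that $D\Psi\,v=0$. From \eqref{pull} with
$b=0$ we get first $dp(v)=0$ and then $\alpha(v)=0$. Thus $v$ is a combination
of the $Q_j$ and $(I+J)\,dq(v)=0$. It follows that $v=0$. $\Box$

\vskip.2cm
In the next lemma a tangent vector of $M$ is written as $(v,w)$, with the
understanding that $w$ and $K$ are absent for $M_1$.

\begin{Lem}\label{main}
There is a constant $C\geq1$ such that, for every sufficiently large admissible
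$\lambda$, there is a smooth map $f:M\lra M$, homotopic to $A_\lambda^m$, whose
differential has the form
\[
df(v,w)=\big(U(v+Kw),\;\delta_\lambda^{-m}w\big).
\]
The linear maps $U$ and $K$ depend on the point and satisfy
\begin{equation}\label{est}
C^{-1}\lambda^m|v|\leq|Uv|\leq C\lambda^{m+1}|v|,\qquad \|K\|\leq C/\lambda.
\end{equation}
\end{Lem}
{\sc Proof.}
We first define smooth maps $e^j_1,\ldots,e^j_j:M^{j-1}\lra\fh$, for
$1\leq j\leq m$. The space $M^0$ is a point and $e^1_1=Z$. Suppose that $j<m$ and
that the $e^j_i$ satisfy the hypothesis of Lemma~\ref{hor} with $Y=M^{j-1}$.
Let $\Phi^j_y$ be the family given by that lemma, and set
\[
e^{j+1}_i(y,x)=D\Phi^j_y(x)\,e^j_i(y)\quad\mbox{for }i\leq j,\qquad e^{j+1}_{j+1}=Z.
\]
By (ii) and (iii), the new vectors again satisfy the independence hypothesis.
None of these objects depends on $\lambda$, and neither will the constants below.

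Given $x\in M$, we define
\[
x_1=A_\lambda x,\qquad x_{j+1}=A_\lambda\,\Phi^j_{(x_1,\ldots,x_{j-1})}(x_j),
\qquad f(x)=x_m.
\]
Since $\H^n$ is contractible, $f$ is homotopic to $A_\lambda^m$.
Let $(v_j,w_j)$ be the image of $(v,w)$ under the differential of
$x\mapsto x_j$. The two factors of $\H^n\times\H^n$ commute, so the maps
$\Phi^j$ do not affect the second component. Thus $w_j=\delta_\lambda^{-j}w$ and
$|w_j|\leq|w|$. For the first component we have $v_1=\delta_\lambda v$ and
\begin{equation}\label{rec}
v_{j+1}=\delta_\lambda\big(D\Phi^j\,v_j+\rho_j\big),\qquad
|\rho_j|\leq C_0\Big(|w|+\sum_{i<j}|v_i|\Big).
\end{equation}
The term $\rho_j$ collects the derivatives with respect to the parameters and to
the second factor. We write $v_m=Uv+Vw$.

By compactness and (i), there is $c>0$ such that $|D\Phi^j\zeta|\geq2c|\zeta|$
for all $\zeta\in\fh$. Let $\eta=c/(2C_0)$. We claim that, for large $\lambda$,
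\begin{equation}\label{grow}
|w|\leq\eta|v_1|\quad\mbox{implies}\quad|v_{j+1}|\geq c\lambda|v_j|
\quad\mbox{for all }j<m.
\end{equation}
If the conclusion holds for the indices below $j$ and $c\lambda\geq1$, then
\[
|\rho_j|\leq C_0\Big(\eta+\frac m{c\lambda}\Big)|v_j|\leq c\,|v_j|
\]
for large $\lambda$. Since $\delta_\lambda$ stretches every vector at least by
$\lambda$, the claim follows from \eqref{rec}.
Taking $w=0$, we obtain $|Uv|\geq c^{m-1}\lambda^m|v|$. In particular $U$ is
invertible, and we set $K=U^{-1}V$. If $v=-Kw\neq0$, then $v_m=0$, so the
hypothesis of \eqref{grow} must fail. Hence
$|w|>\eta|v_1|\geq\eta\lambda|Kw|$, which is the bound on $K$.

We turn to the upper bound for $U$, and take $w=0$ and $|v|=1$. We prove by
induction on $j$ that
\begin{equation}\label{dec}
v_j=\sum_{i=1}^jc_i\,e^j_i(x_1,\ldots,x_{j-1})+r_j,\qquad
c_i=O(\lambda^{j+1}),\quad r_j=O(\lambda^j).
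\end{equation}
For $j=1$ this is the definition of $\delta_\lambda$. Assume it up to the index
$j$. Then $v_i=O(\lambda^j)$ for $i<j$, hence $\rho_j=O(\lambda^j)$ and
\[
D\Phi^j\,v_j+\rho_j=\sum_{i=1}^jc_i\,e^{j+1}_i(x_1,\ldots,x_j)+r',
\qquad r'=O(\lambda^j).
\]
The vectors $e^{j+1}_i$ in this sum are horizontal, so $\delta_\lambda$ multiplies
them only by $\lambda$. Moreover,
\[
\delta_\lambda r'=\lambda^2\alpha(r')\,Z+\lambda\big(r'-\alpha(r')Z\big).
\]
As $Z=e^{j+1}_{j+1}$, this gives \eqref{dec} for $j+1$. For $j=m$ we get
$Uv=O(\lambda^{m+1})$. $\Box$

\begin{Rem}{\rm
Each application of $\delta_\lambda$ gives one extra factor $\lambda$ to the
vertical direction. The maps $\Phi^j$ keep horizontal the directions that have
already received it, so the $m$ extra factors go to $m$ different directions.
Alternating horizontal approximation with dilation is the scheme used by
S. Wenger and R. Young, \cite{WY}, to construct H\"older maps into Carnot groups.
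Correcting a Pfaffian equation by fast oscillations goes back to the method of
J. Nash, \cite{Nas}, and has been applied to Heisenberg targets by A. Schikorra,
\cite{Sch}. In Lemma~\ref{hor} the correction is exact and invertible, which is
what gives a lower bound in \eqref{est} along with the upper one.
}\end{Rem}

\begin{The}\label{exp}
Let $n\geq2m+2$ and $\ep>0$. Then the Heisenberg nilmanifold $M_1$ carries a smooth
expanding map $f$ with $\kappa(f)<1+\frac1m+\ep$.
\end{The}
{\sc Proof.}
The map of Lemma~\ref{main} has $df=U$. By \eqref{est}, it is expanding for large
$\lambda$ and
\[
\kappa(f)\leq\frac{(m+1)\log\lambda+\log C}{m\log\lambda-\log C}.
\]
The right hand side tends to $1+\frac1m$ as $\lambda\to\infty$. $\Box$

\begin{The}\label{ano}
Let $n\geq2m+2$ and $\ep>0$. Then the nilmanifold $M_2$ carries a smooth Anosov
diffeomorphism $f$ with $\kappa(f)<1+\frac1m+\ep$.
\end{The}
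{\sc Proof.}
Let $f_1$ be the map of Lemma~\ref{main}. Its differential is invertible, so it is
a covering. Being homotopic to the diffeomorphism $A_\lambda^m$, it is a
diffeomorphism. The exchange of the two factors preserves $\Gamma$ and induces an
involution $\iota$ of $M_2$. We define
\[
f_2=\iota\circ f_1\circ\iota,\qquad f=f_2^{-1}\circ A_\lambda^{-m}\circ f_1.
\]
The differential of $f_2$ has the form
\[
df_2(v',w')=\big(\delta_\lambda^{-m}v',\;U'(w'+K'v')\big),
\]
where $U'$ and $K'$ satisfy \eqref{est}. Therefore the equality
$(v',w')=df(v,w)$ is equivalent to
\begin{equation}\label{cross}
v'=U(v+Kw),\qquad w=U'(w'+K'v').
\end{equation}
Let $\lambda$ be large and suppose that $|w|\leq|v|$. The first equation gives
\[
\frac{\lambda^m}{2C}\,|v|\leq|v'|\leq2C\lambda^{m+1}|v|,
\]
and then the second one gives
\[
|w'|\leq C\lambda^{-m}|w|+C\lambda^{-1}|v'|\leq\frac12\,|v'|.
\]
Thus $df$ maps the cone $\{|w|\leq|v|\}$ strictly into itself. On this cone it
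multiplies the norm $\max\{|v|,|w|\}$ by a factor between $\lambda^m/(2C)$ and
$2C\lambda^{m+1}$. The equations \eqref{cross} keep their form when
$(v,w,v',w')$ is replaced by $(w',v',w,v)$. Hence the same holds for $df^{-1}$ and
the cone $\{|v|\leq|w|\}$.

By the cone criterion, see Section~6.4 of \cite{KH}, the diffeomorphism $f$ is
Anosov, and its unstable and stable bundles lie in these two cones. As in
Theorem~\ref{exp}, both $\kappa_u(f)$ and $\kappa_s(f)$ are less than
$1+\frac1m+\ep$ for large $\lambda$. $\Box$

\begin{Cor}\label{nofree}
There is no constant $\kappa_0>1$ such that every closed manifold carrying an
Anosov diffeomorphism of pinching less than $\kappa_0$ is homeomorphic to a flat
manifold. The same is true for expanding maps.
\end{Cor}

This corollary answers the flatness question left by the work of M. Brin,
\cite{Bri}, and of M. Brin and A. Manning, \cite{BM}, on Anosov diffeomorphisms
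with pinched spectrum. Their theorem shows that the inequalities
\begin{equation}\label{brin}
\kappa_s(f)<1+\frac1{\kappa_u(f)},\qquad\kappa_u(f)<1+\frac1{\kappa_s(f)}
\end{equation}
make $f$ topologically conjugate to an affine map of an infranilmanifold.
By Remark~\ref{alg}, affine maps satisfying both inequalities exist only on flat
manifolds. Uniform quasiconformality on the stable and unstable bundles also leads
to flat manifolds when these bundles have dimension at least three, by a theorem
of B. Kalinin and V. Sadovskaya, \cite{KS}. To our knowledge, it was not known
whether \eqref{brin}, or any stronger bound on the pinching independent of the
dimension, forces flatness. Theorem~\ref{ano} with $m=2$ and $n=6$ already
gives a non-toral nilmanifold of dimension $26$ on which \eqref{brin} holds.

A bound that depends on the dimension does force flatness, by an entropy count.

\begin{The}\label{low}
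Let $f$ be an Anosov diffeomorphism or an expanding map of a closed connected
manifold of dimension $d\geq2$. If $\kappa(f)<1+\frac1d$, then the manifold is
homeomorphic to a flat one.
\end{The}
{\sc Proof.}
In the Anosov case, $\kappa(f)<3/2$ implies \eqref{brin}. Thus $f$ is
topologically conjugate to an affine map $L$ of an infranilmanifold. In the
expanding case this holds by the theorems of M. Shub and M. Gromov, \cite{Shu},
\cite{Gro81}; there, ``unstable leaf'' will mean the universal cover.
Let $L_*$ be the linear part of $L$ and let $\chi_1\leq\cdots\leq\chi_\ell$ be its
positive exponents, so that $\ell\leq d$ is the dimension of $E^u$.

The conjugacy $h$ takes unstable leaves of $L$ to those of $f$, and it is uniformly
continuous for the intrinsic distances $d^u$ of the leaves. Hence
\[
d^u(hx,hy)\leq C\big(1+d^u(x,y)\big).
\]
Take $y=x\exp X$, with $X\neq0$ in the unstable subalgebra of $L_*$. Then
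\[
d^u(f^khx,f^khy)\leq C\big(1+|L_*^kX|\big).
\]
The left hand side grows at an exponential rate at least $a_u$. Since $X$ is
arbitrary, $\chi_1\geq\log a_u$.

The topological entropy of $L$ is $\chi_1+\cdots+\chi_\ell$. That of $f$ is at most
$\ell\log b_u$, by Ruelle's inequality and the variational principle, see
\cite{KH}. As the two entropies agree,
\[
(\ell-1)\chi_1+\chi_\ell\leq\ell\,\kappa_u(f)\log a_u\leq\ell\,\kappa_u(f)\,\chi_1.
\]
It follows that $\kappa_u(L)=\chi_\ell/\chi_1\leq1+\ell\,(\kappa_u(f)-1)<2$.
In the Anosov case the same argument applies to $f^{-1}$. Thus $\kappa(L)<2$, and
by Remark~\ref{alg} the nilpotent group is abelian. $\Box$

\begin{Rem}{\rm
The order $1/d$ in Theorem~\ref{low} is optimal. With $n=2m+2$,
Theorem~\ref{exp} gives dimension $d=4m+5$ and pinching below
$1+\frac4{d-5}+\ep$. Theorem~\ref{ano} gives dimension $d=8m+10$ and pinching below
$1+\frac8{d-10}+\ep$.
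}\end{Rem}

The expanding maps of Lemma~\ref{main} also have a Riemannian counterpart.
Suspending the dilations of $\H^n$ produces complex hyperbolic space, whose
sectional curvature ranges over $[-4,-1]$. We now suspend our maps instead.

\begin{The}\label{cur}
Let $n\geq2m+2$ and $\ep>0$. Then the complex hyperbolic space of complex dimension
$n+1$ is quasi-isometric to a complete Riemannian manifold, diffeomorphic to
$\R^{2n+2}$, whose sectional curvatures lie in
\[
\Big[-\Big(1+\frac1m\Big)^2-\ep,\;-1\Big].
\]
\end{The}
{\sc Proof.}
Let $f:M_1\lra M_1$ be given by Lemma~\ref{main}, and set $\mu=\lambda^m$ and
$T=\log\mu$. The map $f$ lifts to a diffeomorphism $F$ of $\H^n$ such that
$F(\gamma x)=\delta_\mu(\gamma)F(x)$ for $\gamma\in\H^n(\Z)$.
Denote by $G$ the left invariant metric of $\H^n$ and write
\[
F^*G=G\big(e^{2T(I+E)}\,\cdot\,,\,\cdot\,\big).
\]
Here $E$ is a smooth field of symmetric endomorphisms that descends to $M_1$.
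By \eqref{est}, its eigenvalues lie in $[-C_1/T,\,1/m+C_1/T]$, where $C_1=\log C$.

Given $0<\eta<1$, choose a smooth function $\varphi:[0,1]\lra[0,1]$, equal to $0$
near $0$ and to $1$ near $1$, with $0\leq\varphi'\leq1+\eta$. We define
\[
G_\tau=G\big(e^{2\tau I+2T\varphi(\tau/T)E}\,\cdot\,,\,\cdot\,\big)
\quad\mbox{for }0\leq\tau\leq T,
\]
and extend this family to all $\tau\in\R$ by $G_{\tau+T}=F^*G_\tau$. The extension
is smooth, since $G_\tau=e^{2\tau}G$ near $0$ and $G_\tau=e^{2(\tau-T)}F^*G$ near
$T$. For $R\geq1$, consider on $\R\times\H^n$ the metric
\[
\hat G=d\tau^2+R^2G_\tau.
\]
For $\tau$ in a bounded interval it is uniformly comparable with $d\tau^2+G$,
hence it is complete. The map $(\tau,x)\mapsto(\tau-T,Fx)$ is an isometry, so it
suffices to compute the curvature on the compact set $[0,T]\times M_1$.

There the shape operator of the slices and its derivative are
\[
S=I+\varphi'(\tau/T)\,E,\qquad\der_\tau S=\frac1T\,\varphi''(\tau/T)\,E,
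\]
whatever the value of $R$. For $\lambda$ large, the eigenvalues of $S$ lie in
$[1-2\eta,\,1+\frac1m+2\eta]$ and $\|\der_\tau S\|\leq\eta$. We fix such a $\lambda$.
With respect to $\hat G$, the intrinsic curvature of the slices is $O(R^{-2})$ and
the covariant derivative of $S$ along them is $O(R^{-1})$. We split the space of
bivectors into those divisible by $\der_\tau$ and those tangent to the slice.
The Riccati, Gauss and Codazzi equations show that the curvature operator is
\[
-\big(\der_\tau S+S^2\big)\oplus\big(-\Lambda^2S\big)+O(R^{-1}).
\]
Its eigenvalues, and therefore the sectional curvatures, lie within
$O(\eta)+O(R^{-1})$ of the interval $[-(1+\frac1m)^2,-1]$. Taking $\eta$ small and
$R$ large, and multiplying $\hat G$ by a constant close to one, we get the stated
bounds.

It remains to compare $\hat G$ with $\hat G_0=d\tau^2+\delta_{e^\tau}^*G$. This is
a left invariant metric on the solvable group that acts simply transitively on
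complex hyperbolic space, so it is bi-Lipschitz equivalent to that space.
We use the conjugacy argument of \cite{Shu}. The maps $\delta_\mu^{-1}F$ and
$F^{-1}\delta_\mu$ commute with the lattice, hence they have bounded displacement
for $G$. Since $F^{-1}$ and $\delta_\mu^{-1}$ are contractions, the uniform limits
\[
h=\lim_{k\to\infty}\delta_\mu^{-k}F^k,\qquad h'=\lim_{k\to\infty}F^{-k}\delta_\mu^k
\]
exist and have bounded displacement. They satisfy $hF=\delta_\mu h$ and
$h'\delta_\mu=Fh'$. A map of bounded displacement that commutes with $F$, or with
$\delta_\mu$, is the identity. Thus $h'=h^{-1}$.

The bijection $H(\tau,x)=(\tau,h(x))$ conjugates the isometry
$(\tau,x)\mapsto(\tau-T,Fx)$ of $\hat G$ to the isometry
$(\tau,x)\mapsto(\tau-T,\delta_\mu x)$ of $\hat G_0$. Two points at distance at most
one can be moved by a power of the relevant isometry into the slab
$|\tau|\leq T+1$. On a neighbourhood of this slab the two metrics are comparable
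and $H$ has bounded displacement. Hence $H$ and $H^{-1}$ send such pairs to pairs at
uniformly bounded distance. Both spaces are geodesic, so $H$ is a
quasi-isometry. $\Box$

\begin{Cor}
For every $\ep>0$, all complex hyperbolic spaces of sufficiently large dimension
are quasi-isometric to complete simply connected manifolds with sectional
curvature in $[-1-\ep,-1]$.
\end{Cor}

The problem of finding the best pinching in the quasi-isometry class of a rank one
symmetric space has been studied by P. Pansu, see \cite{Pan08} and \cite{Pan20}.
For compact quotients of complex hyperbolic space the interval $[-4,-1]$ cannot be
shortened, by the theorems of L. Hern\'andez, \cite{Her}, and of S.-T. Yau and
F. Zheng, \cite{YZ}. The corollary shows that without a cocompact group no
obstruction uniform in the dimension survives. The rate in Theorem~\ref{cur} has
again the right order. Indeed, curvature in $[-k^2,-1]$ in real dimension $2n+2$
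bounds the conformal dimension of the boundary by $(2n+1)k$, while for complex
hyperbolic space this quasi-isometry invariant equals $2n+2$, see \cite{Pan89}.
The infimum $k_n$ of the possible values of $k$ thus satisfies
\[
1+\frac1{2n+1}\;\leq\;k_n\;\leq\;1+\frac1{\lfloor n/2\rfloor-1}
\qquad\mbox{for }n\geq4.
\]

\vskip.25cm
Our bounds determine $k_n-1$, and the distance from one of the threshold in
Theorem~\ref{low}, only up to a bounded factor. The exact constants are not
obtained here. Any increase in the number of directions that Lemma~\ref{hor} can
make horizontal, at present about $n/2$, would improve the upper bounds.

\end{document}
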